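# Nearly Minimal Decomposition of General Symmetric Tensors in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient algorithms for minimal symmetric tensor decomposition, including the moment matrix extension method analyzed by Shi, Lindberg and Kileel, require the rank to be well below its generic value. Apart from a few classical formats, they therefore apply to a set of tensors of measure zero. We give a polynomial-time approximation scheme for general tensors. For every $\varepsilon>0$, in every dimension and order, a Gaussian random symmetric tensor can be decomposed in randomized polynomial time with at most $1+\varepsilon$ times the minimal number of terms. The same holds for any tensor after an exponentially small random perturbation. The main tool is a theorem on square polynomial systems that assumes nothing about solutions at infinity or conditioning along a path: all but an $\varepsilon$ fraction of the equations can be solved in polynomial time. Its proof uses a Brownian homotopy that gives up an equation whenever the solution becomes too sensitive to it. Bézout's theorem shows that this happens rarely.

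## 1. Introduction

A *decomposition* of a symmetric tensor $\varphi\in S^d\mathbb C^{n+1}$ is an expression
$$\varphi=\sum_{i=1}^R\lambda_i z_i^{\otimes d},$$
and the least possible $R$ is the *rank* of $\varphi$. The space of tensors has dimension $N=\binom{n+d}{n}$. Outside a proper algebraic subset the rank takes a single value $r_{\rm gen}\ge N/(n+1)$. For $d\geq3$ this value is $\lceil N/(n+1)\rceil$, with four known exceptions [1].

Shi, Lindberg and Kileel [19] ask how far the rank bounds for efficient decomposition can be pushed. They also begin the study of efficient algorithms for tensors with more than one decomposition. A general tensor is the natural test for both questions. Its rank is of order $n^{d-1}$ for fixed $d$, whereas algebraic algorithms reach $O(n^{\lfloor d/2\rfloor})$, and its minimal decomposition is almost never unique.

### 1.1. Our contributions

**Theorem 1.1.** *Fix $\varepsilon\in(0,1]$. There are randomized algorithms that take $\varphi\in S^d\mathbb C^{n+1}$, for any $n\ge1$ and $d\ge3$, and an integer $L\ge2$. They use $(NL)^{O_\varepsilon(1)}$ operations and achieve the following with probability at least $1-1/L$.*

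1. *For every $\varphi$, they find a sum of at most $(1+\varepsilon)r_{\rm gen}$ rank-one terms within distance $2^{-L}\|\varphi\|$ of $\varphi$.*
2. *Let $\varphi=\varphi_0+\sigma\Gamma$, where $\|\varphi_0\|\le1$, $2^{-L}\le\sigma\le1$, and the $N$ distinct entries of $\Gamma$ are independent standard complex Gaussians. Then they compute an exact decomposition of $\varphi$ with at most $(1+\varepsilon)\operatorname{rank}(\varphi)$ terms. Here the probability is also over $\Gamma$.*

Exact decompositions are computed in the sense of Smale's 17th problem, which Section 2 recalls.

The main case is that of bounded $n$ and growing $d$, and it is already difficult for ternary forms. A general ternary form has rank $d^2/6+O(d)$, but some have rank $d^2/4+O(d)$ [12]. Thus no construction that decomposes every ternary form exactly can prove Theorem 1.1.

We handle this case with a result on general polynomial systems (Theorem 3.2). Given a map $\Phi:\mathbb C^N\to\mathbb C^N$ of size $Q$ and one point where its Jacobian determinant is at least $Q^{-N}$, it solves all but $\varepsilon N$ of the equations $\Phi(x)=G$, to exponential accuracy, in time $Q^{O(1/\varepsilon)}$. In suitable coordinates on tensors, each unsolved equation costs one extra rank-one term.

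### 1.2. Related work

Moment matrix extension [7, 19], Koszul–Young flattenings [15, 18] and simultaneous diagonalization give efficient minimal decompositions at low rank. Such methods reach general tensors only for binary forms, quadrics and a few small formats. Homotopy continuation has been used at the generic rank [5, 13], without a polynomial bound on its cost.

On the side of existence, Blekherman and Teitler [6] proved that every rank is at most $2r_{\rm gen}$. Section 2.1 gives an algorithmic form of their argument. See [12, 14] for other upper bounds. Buczyński and Michałek [8] recently showed that the maximal rank of $n\times n\times n$ tensors is asymptotic to the generic rank. The construction for large $n$ in Section 5 is a symmetric counterpart of that result. The main contribution of the present paper is in Sections 3 and 4.

The solutions of Smale's 17th problem [4, 9, 16] use randomness in all the coefficients of a system. In tensor decomposition only the constant terms vary, and there are large families of solutions at infinity. For related evidence of ill-conditioning see [3].

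We borrow several ideas. Lemma A.1 is a version of the lemma on the logarithmic derivative, in the spirit of Carne's Brownian treatment of Nevanlinna theory [11]. Power series are used to choose step sizes in [21]. Lemma 4.1 is the barycentric spanner construction of [2], and Lemma 5.1 is the stationarity argument of Taveira Blomenhofer and Casarotti [20].

### 1.3. Paper outline

Section 2 fixes the model of computation and obtains the factor $2$. Section 3 proves the theorem on polynomial systems, and Section 4 applies it to tensors in few variables. Section 5 treats many variables and finishes the proof of Theorem 1.1. The discretization of the homotopy is in Appendix A.

## 2. Preliminaries

We identify a tensor with its $N$ distinct entries $\varphi_\alpha$, indexed by $\alpha\in\mathbb Z_{\ge0}^{n+1}$ with $|\alpha|=d$. Thus $(z^{\otimes d})_\alpha=z^\alpha$. The Euclidean norm is $\|\cdot\|$. Products such as $z^{d-1}v$ are taken in the symmetric algebra.

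We will twice use the following form of Markov's inequality:
$$X\le a,\quad \mathbb EX\ge-b\quad\Longrightarrow\quad \Pr(X\ge-a-2b)\ge\tfrac12.\tag{1}$$

**Model of computation.** As in [4, 19], arithmetic is exact and has unit cost. We also allow comparisons, square roots, exponentials, logarithms, and sampling of uniform and Gaussian variables. An *approximate zero* of a polynomial system is a point from which Newton's method converges quadratically to a zero. If there are more variables than equations, a specified set of variables is held fixed. To *compute an exact decomposition* means to find an approximate zero of a system whose zeros explicitly give decompositions.

### 2.1. Warm-up: Newton's method at a relation

**Definition 2.1.** A *relation* of length $\rho$ is an identity $\sum_{i=1}^\rho\lambda_iz_i^{\otimes d}=0$ with all $\lambda_i\ne0$. Its *tangent span* is $E=\sum_i z_i^{d-1}\cdot\mathbb C^{n+1}$. The relation is *full* if $E=S^d\mathbb C^{n+1}$.

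**Lemma 2.2.** *Given a full relation of length $\rho$, one can compute an exact decomposition of any $\varphi$ with $\rho$ terms. Relative residual $2^{-L}$ is reached in $(N\rho L)^{O(1)}$ operations.*

*Proof.* The map $f(v)=\sum_i\lambda_i(z_i+v_i)^{\otimes d}$ vanishes at $0$, and its derivative there has image $E$. Keep $N$ variables for which the derivative is invertible, and set the others to zero. The coefficients of $f$ bound its second derivative on the unit ball. Kantorovich's theorem then gives an explicit $t>0$ for which $0$ is an approximate zero of $f(v)=t\varphi$. Run Newton's method and divide the weights by $t$. ∎

For generic $z_1,\dots,z_{r_{\rm gen}}$, the relation $\sum_i(z_i^{\otimes d}-z_i^{\otimes d})=0$ is full by Terracini's lemma. This gives $2r_{\rm gen}$ terms, as in [6].

**Remark 2.3.** For $d=2a+1$, the monomial $x_0x_1^ax_2^a$ has rank $(d+1)^2/4$ [10]; see also [19, Section 5]. By Lemma 2.2, no full relation in three variables is shorter than this. So this method cannot give a factor asymptotically below $3/2$ when $n=2$.

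## 3. The exchange homotopy

Throughout this section $Q$ exceeds a sufficiently large absolute constant.

**Condition 3.1.** The map $\Phi:\mathbb C^N\to\mathbb C^N$ is polynomial, $x^*\in\mathbb C^N$, and the following hold.

1. The dimension $N$, the degree of $\Phi$, the size of a given arithmetic circuit for $\Phi$, and $\|x^*\|$ are at most $Q$. The absolute values of the coefficients of $\Phi$ sum to at most $2^Q$.
2. $\|\Phi(x)\|\le Q$ whenever $\|x-x^*\|_\infty\le2/Q$.
3. $|\det d\Phi(x^*)|\ge Q^{-N}$.

**Theorem 3.2.** *Assume Condition 3.1 and let $1\le s\le N$. There is a randomized algorithm, using $Q^{O(N/s)}$ operations, with the following behavior. It first draws $x_0\in\mathbb C^N$ and $\zeta\in\mathbb C$ with $\|\Phi(x_0)\|\le Q$ and $|\zeta|\le e^{-Q}$. It then reads a vector $G\in\mathbb C^N$. For each fixed $G$ with $\|G\|\le Q$, with probability at least $1-1/Q$, it returns a set $J\subseteq[N]$ with $|J|>N-s$ and an approximate zero of*
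$$\Phi_j(x)=(1-\zeta)G_j+\zeta\,\Phi_j(x_0),\qquad j\in J,\tag{2}$$
*with residual at most $2^{-Q}$.*

We first describe a process in continuous time.

### 3.1. Key constructions

Let $J,K\subseteq[N]$ satisfy $|J|+|K|=N$. We call the equations in $J$ *active* and the variables in $K$ *frozen*. For $w\in\mathbb C$ define
$$\Psi_w^{J,K}(x)=\Big(\big(e^{-w}(\Phi_j(x)-G_j)\big)_{j\in J},\ (x_k)_{k\in K}\Big).$$
Write $g=(d\Psi_w^{J,K})^{-1}$ where this inverse exists. The entry $g_{kj}$ measures the sensitivity of variable $k$ to the active equation $j$.

For $j\in J$ and $k\notin K$, the *exchange* $(j,k)$ replaces $(J,K)$ by $(J',K')=(J\setminus\{j\},K\cup\{k\})$. By Cramer's rule,
$$|\det d\Psi_w^{J',K'}|=|g_{kj}|\cdot|\det d\Psi_w^{J,K}|.\tag{3}$$
Set
$$\tau=2Q^2,\qquad B=Q^{22\lceil N/s\rceil},\qquad q_{jk}=\frac{|g_{kj}|^2}{B\,(1+|x_k|^2)^2}.$$
Let $w(t)$ be a complex Brownian motion with $w(0)=0$ and $\mathbb E|w(t)|^2=t$.

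> **Algorithm 1** (exchange homotopy).
>
> 1. Draw $x_0$ uniformly from the polydisc $\|x-x^*\|_\infty\le1/Q$, conditioned on $|\det d\Phi(x_0)|\ge Q^{-4N}$. Set $x(0)=x_0$, $J=[N]$ and $K=\varnothing$.
> 2. For $0\le t\le\tau$, move $x(t)$ continuously so that $\Psi^{J,K}_{w(t)}(x(t))$ stays constant.
> 3. Meanwhile, perform each available exchange $(j,k)$ at rate $q_{jk}$.

To realize Step 3, take independent unit Poisson processes $\Pi_{jk}$ on $[0,\tau]\times[0,\infty)$. An exchange occurs at each point of $\Pi_{jk}$ below the graph of the current rate $q_{jk}$. We call the intervals between exchanges *epochs*. There are at most $N$ exchanges, so
$$\mathbb E\int_0^\tau\sum_{j,k}q_{jk}\,dt\le N.\tag{4}$$

The condition in Step 1 has probability at least $1/2$. Indeed, the inequalities of Cauchy and Hadamard give $|\det d\Phi|\le Q^{2N}$ on the polydisc. By plurisubharmonicity, the mean of $\log|\det d\Phi|$ there is at least $-N\log Q$. Now apply (1).

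Step 2 is almost surely well defined. Within an epoch, the nonsingular solutions form an algebraic curve over the parameter $e^w$. This curve is a finite covering away from finitely many parameter values. Almost surely, $e^{w(t)}$ avoids those values after the start of the epoch, and the implicit function theorem applies at the start itself. By (3), the Jacobian is still invertible after an exchange.

Put $u=\Phi(x_0)-G$, so that $\|u\|\le2Q$. The active coordinates of $\Psi$ always equal $u_J$. Hence $x(\tau)$ solves (2) with $\zeta=e^{w(\tau)}$.

### 3.2. Exchanges are rare

Each exchange gains a factor $B$ in volume, and Bézout's theorem limits the volume available.

**Lemma 3.3.** *The probability of at least $s$ exchanges is at most $Q^{-3N}$.*

*Proof.* Fix the path $w$, and define measures on $\mathbb C^N$ by
$$\mu_t^{J,K}=|\det d\Psi^{J,K}_{w(t)}(x)|^2\prod_{k\in K}(1+|x_k|^2)^{-2}\,dx.$$
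Each is the pullback under $\Psi^{J,K}_{w(t)}$ of a measure that does not depend on $t$. We use three facts.

First, continuation from time $t_1$ to time $t_2$ with $(J,K)$ fixed is injective and holomorphic where it is defined. It preserves the value of $\Psi$. So it carries $\mu_{t_1}^{J,K}$ to a measure bounded by $\mu_{t_2}^{J,K}$.

Second, (3) gives $q_{jk}\,\mu_t^{J,K}=B^{-1}\mu_t^{J',K'}$.

Third, by Bézout's theorem each value of $\Psi$ has at most $Q^N$ nonsingular preimages. The process stays in the region where the active coordinates of $\Psi$ have modulus at most $2Q$. The $\mu_t^{J,K}$-measure of this region is at most
$$Q^N(4\pi Q^2)^{|J|}\pi^{|K|}\le Q^{4N}.$$

The Lebesgue density of $x_0$ is at most $Q^{2N}$, and $|\det d\Phi(x_0)|^2\ge Q^{-8N}$. So the law of $x_0$ is bounded by $Q^{10N}\mu_0^{[N],\varnothing}$.

Fix a list of $l$ exchanges leading to $(J,K)$. Consider the law of $x(t)$ restricted to the event that exactly these exchanges have occurred by time $t$. We claim that it is at most
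$$Q^{10N}(\tau/B)^l\,\mu_t^{J,K}.$$
For $l=0$ this is the first fact. For the inductive step, multiply the previous bound by the rate of the last exchange and use the second fact. Then transport to time $t$ by the first fact, and integrate over the time of that exchange.

The same integration, with the third fact, shows that a given list of $s$ exchanges occurs first with probability at most $Q^{14N}(\tau/B)^s$. There are at most $N^{2s}$ lists. Since $N^2\tau\le Q^5$ and $B^s\ge Q^{22N}$, the total probability is at most $Q^{14N+5N-22N}$. ∎

### 3.3. The path stays singly exponential

Write $\xi(t)=(x(t),g(t))\in\mathbb C^{N+N^2}$. Within an epoch, $\xi$ is locally a holomorphic function of $w$, and primes denote derivatives in $w$.

**Lemma 3.4.** *There is $H=B^{O(1)}$ such that, with probability $1-O(Q^{-3})$,*
$$|w(t)|\le Q^3\quad\text{and}\quad\|\xi(t)\|_\infty\le2^H\qquad\text{for all }t\le\tau.\tag{5}$$

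*Proof.* The bound on $w$ follows from Doob's inequality.

Differentiating the equations in Step 2 gives $x_k'=\sum_{j\in J}g_{kj}u_j$. Therefore
$$\frac{|x_k'|^2}{(1+|x_k|^2)^2}\le4Q^2B\sum_{j}q_{jk}.$$
By Itô's formula, the left side is the drift of the continuous nonnegative process $Y=\log(1+|x_k|^2)$. Optional stopping and (4) give
$$h\Pr(\sup Y\ge h)\le Q+4Q^2BN.$$
Taking $h=Q^8B$ bounds all the coordinates of $x$ with probability $1-O(Q^{-4})$.

While these bounds on $w$ and $x$ hold, the process $\ell=\log|\det d\Psi|$ is at most some $H_0=B^{O(1)}$. Within an epoch, $\ell$ is locally harmonic in $w$, so it is a local martingale. At an exchange it jumps by $\log|g_{kj}|$. The expected number of exchanges with $|g_{kj}|<1$ is at most $\tau N^2/B\le Q^{-17}$.

Stop at the first such exchange, or when one of the earlier bounds fails. Let $\ell^c$ be $\ell$ minus its jumps. Before stopping we have $\ell^c\le\ell\le H_0$. Thus the stopped process $H_0-\ell^c$ is a nonnegative local martingale, with initial value at most $H_0+4N\log Q$. With probability at least $1-Q^{-3}$, it never exceeds $Q^3$ times this number. Hence $|\det d\Psi|\ge2^{-B^{O(1)}}$ throughout, and Cramer's rule bounds $g$. ∎

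Lemma 3.4 allows exponentially large condition numbers, so the usual bounds for Newton tracking do not suffice. Appendix A uses Taylor polynomials of high degree to prove the following.

**Proposition 3.5.** *Algorithm 1 can be simulated with $B^{O(1)}$ operations and failure probability $O(Q^{-3})$. The simulation draws $x_0$ and $w(\tau)$ before reading $G$. It returns the final set $J$ and an approximate zero of (2), for $\zeta=e^{w(\tau)}$, with residual at most $2^{-Q}$.*

*Proof of Theorem 3.2.* The variable $\operatorname{Re}w(\tau)$ is Gaussian with variance $Q^2$, so it is at most $-Q$ with probability greater than $1/7$. Run the simulation conditioned on this event. The failure probabilities in Lemma 3.3 and Proposition 3.5 grow by a factor of at most $7$. The two rejection samplings can be cut off after $Q$ trials. ∎

**Example 3.6.** Some equations really must be given up if the path is to obey (5). The map $(x_1,\,x_2-x_1^2,\,\dots,\,x_N-x_{N-1}^2)$ satisfies Condition 3.1 with $x^*=0$ and $Q=O(N)$. The only preimage of $(2,\dots,2)$ has $x_N\ge2^{2^{N-1}}$.

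## 4. Tensors in few variables

### 4.1. A basis of rank-one tensors

**Lemma 4.1.** *In $N^{O(n)}$ operations one can find $\omega_1,\dots,\omega_N\in\mathbb C^{n+1}$, with coordinates of modulus one, such that the matrix $V$ with columns $\omega_j^{\otimes d}$ satisfies*
$$1\le|\det V|\le N^{N/2},\qquad \|V^{-1}y\|_\infty\le2\|y\|\quad\text{for all }y.$$

*Proof.* Let $v=\omega^{\otimes d}$, where $\omega$ has first coordinate $1$ and its other coordinates range over the $(d+1)$th roots of unity. There are at most $N^n$ such vectors. By orthogonality of characters, the average of $vv^*$ is the identity.

The mean squared distance from $v$ to any proper subspace is therefore at least $1$. A greedy choice gives a basis with $|\det V|\ge1$. If some $v$ has a coordinate of modulus greater than $2$ in this basis, swap it into that position. This at least doubles $|\det V|$. By Hadamard's inequality there are $O(N\log N)$ swaps.

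At the end, $\|V^{-1}v\|_\infty\le2$ for every $v$. Each $y$ is the average of $(v^*y)v$, and the average of $|v^*y|$ is at most $\|y\|$. ∎

### 4.2. The decomposition algorithm

**Theorem 4.2.** *For $1\le s\le N$, both parts of Theorem 1.1 hold with fewer than $r_{\rm gen}+s$ terms and $N^{O(n)}+(NL)^{O(N/s)}$ operations.*

*Proof.* Let $M(Z)=\sum_{i=1}^{r_{\rm gen}}z_i^{\otimes d}$. This map is dominant. Gaussian elimination at a random point finds $N$ variables whose Jacobian minor $\delta(Z)$ is a nonzero polynomial.

Choose $Z^*$ with independent uniform coordinates on the unit circle. Since $\delta$ has integer coefficients, its Mahler measure is at least one [17], which means that $\mathbb E\log|\delta(Z^*)|\ge0$. Also $|\delta(Z^*)|\le(d\sqrt N)^N\le N^{2N}$. By (1), we have $|\delta(Z^*)|\ge N^{-2N}$ with probability at least $1/2$. Put $Q=(NL)^C$ for a large absolute constant $C$, and try up to $Q$ times to find such a $Z^*$.

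Call the chosen $N$ variables $x$, and fix the others at their values in $Z^*$. Define $\Phi(x)=V^{-1}M(x)$, and let $x^*$ be the value of $x$ in $Z^*$. Then $|\det d\Phi(x^*)|\ge N^{-3N}$. If $\|x-x^*\|_\infty\le1/d$, each entry of $M(x)$ has modulus at most $3N$, so $\|\Phi(x)\|\le6N^2$. The circuit size and the coefficients of $\Phi$ are $N^{O(1)}$. Thus Condition 3.1 holds.

Apply Theorem 3.2, with $G$ to be chosen, and put
$$\varphi'=(1-\zeta)VG+\zeta M(x_0).$$
Any solution $x$ of (2) gives
$$\varphi'=M(x)+\sum_{j\notin J}\big((V^{-1}\varphi')_j-\Phi_j(x)\big)\,\omega_j^{\otimes d}.\tag{6}$$
This decomposition has fewer than $r_{\rm gen}+s$ terms.

For part 1, normalize $\|\varphi\|=1$ and take $G=V^{-1}\varphi$. Then $\|\varphi'-\varphi\|\le(1+NQ)e^{-Q}$. The residual of the approximate zero adds an error of at most $N^22^{-Q}$. The sum is below $2^{-L}$.

For part 2, take
$$G=\frac{V^{-1}\varphi-\zeta\Phi(x_0)}{1-\zeta},$$
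so that $\varphi'=\varphi$. This $G$ depends on $(x_0,\zeta)$, so we compare with a second experiment. Let $\psi$ have the same law as $\varphi$ and be independent of the algorithm's randomness. Give the algorithm the input $(1-\zeta)\psi+\zeta M(x_0)$. It then uses $G=V^{-1}\psi$, which is independent of its randomness. By Markov's inequality, $\|G\|\le Q$ with probability at least $1-1/Q$. The second experiment therefore fails with probability at most $2/Q$.

Conditionally on the algorithm's randomness, the inputs in the two experiments are Gaussian. Their means differ by at most $(1+NQ)|\zeta|$, and their scales are $\sigma$ and $|1-\zeta|\sigma$. Their total variation distance is $O(NQ|\zeta|/\sigma)\le1/Q$. The actual run therefore fails with probability at most $4/Q\le1/L$. Finally, $\operatorname{rank}(\varphi)=r_{\rm gen}$ almost surely. ∎

**Remark 4.3.** The same proof works with the identity matrix in place of $V$. For every $n$ and $d$, it then finds in time $(NL)^{O(1/\varepsilon)}$ a sum of exactly $r_{\rm gen}$ terms that agrees with a Gaussian tensor in all but $\varepsilon N$ entries.

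## 5. Tensors in many variables

For large $n$ the obstruction of Remark 2.3 disappears. We construct a short full relation from generic translates of a small relation.

**Lemma 5.1** (cf. [20]). *Let $E\subseteq S^d\mathbb C^{n+1}$ have dimension $e>0$. Then at most $N/e+e$ generic $\mathrm{GL}(n+1)$-translates of $E$ span $S^d\mathbb C^{n+1}$.*

*Proof.* Let $E_0,E_1,\dots$ be generic translates. Put $S_j=E_1+\dots+E_j$ and $a_j=\dim(E_0\cap S_j)$. The sequence $a_j$ is nondecreasing and bounded by $e$. At the first $j$ with $a_j>0$ the sum $S_j$ is direct, so this $j$ is at most $N/e$. Hence $0<a_j=a_{j+1}$ for some $j\le N/e+e$.

For this $j$, replacing one summand of $S_j$ by a new generic translate does not change $I=E_0\cap S_j$. Replacing the summands one at a time shows that the fixed nonzero space $I$ lies in a generic $S_j$. By invariance, so do any finitely many fixed translates of $I$. These can be chosen to span, because $S^d\mathbb C^{n+1}$ is irreducible. ∎

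**Proposition 5.2.** *For every $\varepsilon>0$ there is $n_0$ with the following property. For $n>n_0$ and $d\ge3$, a full relation of length at most $(1+\varepsilon)N/(n+1)$ can be constructed in polynomial time, with probability one.*

*Proof.* Suppose that a relation of length $\rho$ uses vectors in a coordinate subspace $\mathbb C^k$, and that their $(d-1)$th powers span a space of dimension at least $\kappa$. Multiplying these powers by the other coordinate vectors shows that
$$\kappa(n+1-k)\le\dim E\le\rho(n+1).$$
By Lemma 5.1, adding Gaussian random translates of the relation almost surely gives a full relation. Its length, divided by $N/(n+1)$, is at most
$$\frac{\rho}{\kappa}\cdot\frac{n+1}{n+1-k}+\frac{\rho^2(n+1)^2}{N}.\tag{7}$$

*Large $d$.* Use the finite difference relation
$$\sum_{i=0}^{d+1}(-1)^i\binom{d+1}{i}(1,i)^{\otimes d}=0.$$
Here $\rho=d+2$, $\kappa=d$ and $k=2$. For $n,d\ge5$ we have $N\ge\max(n,d)^5/120$. So (7) is at most $1+\varepsilon$ once both $n$ and $d$ exceed some $d_0(\varepsilon)$.

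*Bounded $d$.* Let $3\le d\le d_0$. Take basis vectors $e_{l,i}$ with $l\in[d-1]$ and $i\in[P]$. For $\gamma\in[P]^{d-1}$ put $z_\gamma=\sum_le_{l,\gamma_l}$. The powers $z_\gamma^{d-1}$ are independent, since each contains a monomial $\prod_le_{l,\gamma_l}$ that occurs in none of the others. Moreover,
$$\sum_\gamma z_\gamma^d=\sum_{|\beta|=d}\binom d\beta\prod_{l=1}^{d-1}\Big(\sum_{i=1}^Pe_{l,i}^{\beta_l}\Big).$$
Expand only the factors with $\beta_l\ge2$. There are at most $\lfloor d/2\rfloor\le d-2$ of them, and the other factors are constants or linear forms. The right side is thus a combination of $O_d(P^{d-2})$ products of $d$ linear forms. By polarization, each product is a combination of $2^{d-1}$ powers.

We obtain a relation with $\kappa=P^{d-1}$, $\rho\le P^{d-1}+O_d(P^{d-2})$ and $k=(d-1)P$. Choose $P$ large in terms of $\varepsilon$ and $d_0$, and then choose $n_0$. Again (7) is at most $1+\varepsilon$. ∎

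*Proof of Theorem 1.1.* If $n>n_0$, apply Proposition 5.2 and Lemma 2.2. If $n\le n_0$, apply Theorem 4.2 with $s=\min\{N,\lfloor\varepsilon r_{\rm gen}\rfloor+1\}$. Then $N/s\le(n_0+1)/\varepsilon$, so the running time is polynomial. ∎

## 6. Discussion and Future Work

General symmetric tensors can be decomposed in polynomial time with nearly the minimal number of terms, in every format. The result has three limits. We do not reach exactly $r_{\rm gen}$ terms in polynomial time, since Theorem 4.2 is exponential for $s=1$. The algorithm does not detect that an input has small rank, so it complements the methods of [19] and does not address their conjecture. Finally, the exponents are large, and we make no claim of practical efficiency.

The main open question is whether the factor $1+\varepsilon$ can be removed. Example 3.6 suggests that this needs properties of the Veronese variety beyond Condition 3.1. Another question is whether Theorem 3.2 has a useful real analogue. Our proof depends on the fact that a planar Brownian path avoids branch points.

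## Appendix A. Additional Proofs for Section 3

### A.1. Taylor coefficients along the path

Within an epoch, $\xi=(x,g)$ solves the square system
$$F(\xi,w)=\big(\Psi_w(x)-c,\ \ d\Psi_w(x)\,g-I\big)=0,$$
where $c$ consists of $u_J$ and the frozen values. The Jacobian of $F$ in $\xi$ is block triangular, with copies of $d\Psi_w$ on the diagonal. Under (5), its inverse along the path has norm $2^{B^{O(1)}}$. The same bound holds for $F$ and its first two derivatives on the region $\|\xi\|_\infty\le2^{H+2}$, $|w|\le Q^3+1$.

By the quantitative implicit function theorem, there is an integer $H_1=B^{O(1)}$ with $H_1\ge H+Q$ such that the following hold as long as the bounds (5) do.

- **(a)** $\|F\|_\infty\le2^{H_1}$ on this region.
- **(b)** If $\|\eta-\xi(t)\|_\infty\le2^{-H_1}$, then $\|\eta-\xi(t)\|_\infty\le2^{H_1}\|F(\eta,w(t))\|_\infty$, and Newton's method from $\eta$ converges quadratically to $\xi(t)$.
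- **(c)** The local solution $\sum_kc_kz^k$ of $F(\,\cdot\,,w(t)+z)=0$ with $c_0=\xi(t)$ converges for $|z|\le2^{-H_1}$ and stays within distance $1$ of $c_0$.

Put $m=5H_1$ and
$$\lambda(t)=\max\Big\{1,\ \max_{i,\ 1\le k\le m}\Big(\frac{|c_{k,i}|}{1+|c_{0,i}|}\Big)^{1/k}\Big\}.$$
By (c) we have $\lambda\le2^{H_1}$. On average $\lambda$ is far smaller. Let $\mathcal G$ be the event (5).

**Lemma A.1.** $\mathbb E\big[\mathbf 1_{\mathcal G}\int_0^\tau\lambda(t)^2\,dt\big]\le B^{O(1)}$.

*Proof.* Writing $(1+|\xi_i^{(k)}|)/(1+|\xi_i|)$ as a telescoping product gives
$$\lambda\le1+\max_f\frac{|f'|}{1+|f|},$$
where $f$ ranges over the functions $\xi_i^{(l)}$ with $l<m$. Define
$$\Theta(f)=\log^2(1+|f|^2)+\log(1+|f|^2).$$
Then
$$\partial\bar\partial\Theta=\frac{2|f|^2+2\log(1+|f|^2)+1}{(1+|f|^2)^2}\ge\frac1{1+|f|^2}.$$
By Itô's formula, the drift of $\Theta(f(t))$ within an epoch is at least $|f'|^2/(1+|f|^2)$.

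Stop at the end of the epoch or when (5) first fails. Until then, (c) and Cauchy's estimate give $|f|\le m!\,2^{mH_1}$, so $0\le\Theta\le B^{O(1)}$. By optional stopping, the expected integral of the drift is $B^{O(1)}$. Sum over the at most $N+1$ epochs and the $m(N+N^2)$ functions $f$. ∎

**Lemma A.2.** *Assume $\mathcal G$, and let $p(z)=\sum_{k\le m}c_kz^k$ be the Taylor polynomial at time $t$. Suppose that $[t,t_1]$ lies in one epoch and that $|w(t')-w(t)|\le1/(8\lambda(t))$ throughout it. Then, for all $t'\in[t,t_1]$ and all $i$,*
$$\|\xi(t')-p(w(t')-w(t))\|_\infty\le2^{-3H_1},\qquad |\xi_i(t')-\xi_i(t)|\le\tfrac12(1+|\xi_i(t)|).$$

*Proof.* For $|z|\le1/(4\lambda)$ we have $|p_i(z)-c_{0,i}|\le(1+|c_{0,i}|)/3$. By (a), the function $F(p(z),w(t)+z)$ is bounded by $2^{H_1}$ on this disc. It vanishes to order at least $m+1$ at $0$. By the Schwarz lemma, it is at most $2^{-4H_1}$ for $|z|\le1/(8\lambda)$.

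The error in the first inequality is continuous in $t'$ and vanishes at $t'=t$. By (b), whenever it is at most $2^{-H_1}$ it is in fact at most $2^{-3H_1}$. So it never exceeds the latter bound. The second inequality follows. ∎

### A.2. Proof of Proposition 3.5

Put $D=3H_1$ and $A=4H_1$. The reflection principle and a union bound over dyadic intervals show that, with probability $1-O(\tau2^De^{-A^2/16})$,
$$|w(t')-w(t)|\le A\sqrt\Delta\qquad\text{whenever }|t'-t|\le\Delta,\quad\Delta\in\{1,\tfrac12,\dots,2^{-D}\}.$$
Assume this event and $\mathcal G$. We first describe the simulation as though Newton's method returned exact zeros, and account for its errors at the end.

**The steps.** Draw $x_0$, $w(\tau)$ and an independent uniform $\theta\in[0,1]$. Other values of $w$ are sampled from their conditional Gaussian laws when they are needed.

At time $t$, compute $c_0,\dots,c_m$ by power series Newton iteration. Put $\Delta_0(t)=(8A\lambda(t))^{-2}$, and choose a power of two $\Delta\in[\Delta_0/8,\Delta_0]$. Note that $\Delta\ge2^{-D}$. Let $t^+$ be the first point of $\theta+\Delta\mathbb Z$ after $t$, or $\tau$ if that comes earlier. By Lemma A.2 and (b), we can compute $\xi(t')$ for any $t'\in[t,t^+]$ up to the next exchange.

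To locate the exchanges, put
$$\bar q_{jk}=\frac{(1+|g_{kj}|)^2}{B(1+|x_k|)^4},\qquad\text{so that}\qquad \tfrac14q_{jk}\le\bar q_{jk}\le2(q_{jk}+1).$$
By Lemma A.2, $\bar q_{jk}$ changes by a factor of at most $64$ during the step. Generate, in chronological order, the points of the processes $\Pi_{jk}$ in $(t,t^+]\times[0,512\,\bar q_{jk}(t)]$. At each point, compute $\xi$ and test whether the point lies below $q_{jk}$. If it does, perform the exchange and start a new step there. If none does, start a new step at $t^+$.

Every tested point lies below the graph of $C(q_{jk}+1)$, for an absolute constant $C$. By (4), the expected number of tests is $O(N+\tau N^2)$.

**The number of steps.** Call a time $t$ *slow* if $t\in\theta+\Delta\mathbb Z$ for some power of two $\Delta$ with $\Delta_0(t)/8\le\Delta\le1$. The process does not depend on $\theta$. Averaged over $\theta$, the number of slow times is therefore at most
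$$\sum_\Delta\frac1\Delta\operatorname{Leb}\{t:\Delta_0(t)\le8\Delta\}\le16\int_0^\tau\frac{dt}{\Delta_0(t)}=1024A^2\int_0^\tau\lambda^2\,dt.$$
By Lemma A.1, its expectation on $\mathcal G$ is $B^{O(1)}$.

Consider a step that starts at a time $t$ that is not slow and ends at a grid point. That point lies on a strictly coarser grid than any grid containing $t$. There are $D+1$ grids. So among any $D+2$ consecutive steps, one starts at a slow time, ends in an exchange, or reaches $\tau$. The expected number of steps is thus $B^{O(1)}$. By Markov's inequality, we may halt after $B^{O(1)}$ operations and lose only $Q^{-3}$ in probability.

**Precision.** Run each Newton iteration to accuracy $2^{-P}$, with $P=C(N+m)H_1$ and $C$ a large constant. The only errors that persist between steps are those in the frozen values. By the bounds in Section A.1, each of the at most $N+1$ epochs amplifies them by at most $2^{O(H_1)}$. Computing Taylor coefficients costs a further factor $2^{O(mH_1)}$. All computed quantities are therefore accurate to within $2^{-5H_1}$, and the rates to within $2^{-Q}$.

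The choice of $\Delta$ and the bound $512\,\bar q_{jk}$ leave room for these errors. A test can give the wrong answer only if a Poisson point lies within $2^{-Q}$ of the graph of its rate. This has probability $O(\tau N^22^{-Q})$.

Finally, hold the frozen variables at their computed values. For $C$ large, the last computed point is then an approximate zero of (2), with residual at most $2^{-Q}$. ∎
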